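\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\Fpb}{\overline{\F}_p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\step}[1]{\bigskip\noindent\framebox{\textbf{#1}}\nopagebreak\bigskip}

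\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\title{Large Galois groups ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K_S$ be the maximal extension of a number field $K$ unramified outside one rational prime $p$. We prove that the degree of $K_S/K$ is divisible by every integer as soon as $K_S$ contains a CM field in which a place above $p$ is split over the maximal totally real subfield. This answers a question of Milne for every imaginary quadratic field and every split prime, and over $\Q$ for $p=35537$, whereas the theorems of Chenevier and of Chenevier and Clozel require ramification at two rational primes. Under the same hypothesis, we show that $\Gal(K_S/K)$ has infinitely many non-isomorphic non-Abelian simple composition factors.
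\end{abstract}

Section \ref{Intro} recalls the question and states our results. In section \ref{Constr}, we construct $p$-adic Galois representations which are unramified outside $p$ and in which a prescribed character appears at $p$. The possible images of their reductions are listed in section \ref{Image}, which completes the proofs. Section \ref{Appl} is devoted to examples, including one over $\Q$.

\section{Introduction}\label{Intro}

Let $K$ be a number field and $S$ a finite set of places containing the infinite ones. Let $K_S$ be the maximal extension of $K$ unramified outside $S$, and write $G_{K,S}=\Gal(K_S/K)$. Even the order of this profinite group is hard to determine. In \cite[chapter I, section 4]{Milne}, J. Milne asks for which primes $\ell$ it is divisible by $\ell^\infty$, and in particular whether all primes have this property when $K=\Q$ and $S$ contains just one finite prime $p$. A stronger question, raised by R. Greenberg, is whether the maps $\Gal(\Qpb/\Q_p)\to G_{\Q,S}$ are injective.

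These questions have been settled when two residue characteristics are allowed. G. Chenevier \cite{Che} proved local injectivity at a split place of a CM field, provided that $S$ also contains all the places above another rational prime $p'$. He and L. Clozel \cite[th\'eor\`eme A]{CC} then proved it over $\Q$ whenever $S$ contains two finite primes. In both cases, one constructs automorphic representations with prescribed ramification at $p$, and this ramification is read off the attached $p'$-adic Galois representations, which ramify at $p'$ as well. One cannot simply take $p'=p$, because the field cut out by a de Rham representation need not contain the one cut out by its Weil--Deligne representation. The case of a single prime is left open in these articles, cf. \cite[section 4.2]{Che} and \cite[remarque 5.3]{CC}.

A related problem is B. Gross's conjecture \cite{Gross} that for each prime $p$ there is a non-solvable number field ramified only at $p$. It follows for $p\geqslant 11$ from Serre's work on modular forms of level $1$, and was proved for the remaining primes by explicit computations in \cite{Dem}, \cite{DGV} and \cite{Die}; further examples are given in \cite{Sch}. For each $p$, these constructions exhibit finitely many simple groups.

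\bigskip

From now on, we fix a prime $p$, and \emph{$S$ always denotes the set of places above $p$ and $\infty$} of the field under consideration. If $F$ is a CM field, we write $F^+$ for its maximal totally real subfield and $c$ for its complex conjugation, and we say that a place $w$ of $F$ is \emph{split} if $w\neq w^c$.

\begin{thm}\label{thm_order}
Let $K$ be a number field. Assume that $K_S$ contains a CM field which has a split place above $p$. Then
\begin{enumerate}[label=(\roman*)]
\item every positive integer divides the degree of a finite extension of $K$ unramified outside $S$, and
\item infinitely many non-isomorphic non-Abelian simple groups occur as composition factors of finite quotients of $G_{K,S}$.
\end{enumerate}
\end{thm}

The hypothesis holds for instance if $K$ contains an imaginary quadratic field in which $p$ splits. We will see in section \ref{Appl} that it also holds for $K=\Q$ and $p=35537$. As far as we know, neither conclusion was known over $\Q$ for any prime $p$. The simple groups in question come from the following statement.

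\begin{thm}\label{thm_quot}
Let $F$ be a CM field which contains $\mu_{2p}$ and has a split place above $p$. For all $\ell$ in a set of primes of density $1$, one of the groups
\[ \SL_\ell(q),\quad \SU_\ell(q),\quad \mathfrak{A}_\ell,\quad \mathfrak{S}_\ell,\quad \SL_2(\F_\ell) \]
is a quotient of $G_{F,S}$, where $q$ denotes some power of $p$.
\end{thm}

With one more place above $p$, we also obtain the Abelian part of the local question.

\begin{thm}\label{thm_local}
Let $F$ be a CM field and $w$ a split place of $F$ above $p$. If $F^+$ has at least two places above $p$, then the compositum $F_S F_w$ contains the maximal Abelian extension of $F_w$. In particular, the residue field of $F_S$ at any place above $w$ is algebraically closed.
\end{thm}

The proofs rest on one family of local components for which the difficulty mentioned above disappears. An automorphic representation of weight $0$ whose component at $w$ is a twist $\St\otimes\psi$ of the Steinberg representation is ordinary at $w$, as observed by D. Geraghty \cite{Ger}, so the character $\psi$ can be read off its $p$-adic Galois representation. On a unitary group of rank $n$ which splits at $w$, every $\psi$ such that $\psi^n=1$ is compatible with a trivial central character, whether or not it extends to a global character. The weight is now imposed, so we cannot produce such representations by letting it tend to infinity as in \cite{CC}; when no level can be added either, we let $n$ grow instead. For $n=\ell$ prime, the outcome is a subgroup of $\GL_\ell(\Fpb)$ which contains a scalar of order $\ell$, but which by class field theory has no quotient of order $\ell$. Very few groups have these two properties.

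Our results do not settle Milne's question over $\Q$ for all $p$. The required CM field is never Abelian over $\Q$ in this case, and we do not know whether it exists for $p=2$, nor whether it exists for infinitely many $p$. We do not prove local injectivity either. Theorems \ref{thm_order} and \ref{thm_quot} use the classification of finite simple groups, whereas theorem \ref{thm_local} does not.

\paragraph*{Conventions}\mbox{}

We fix an isomorphism $\Qpb\simeq\C$. The local Artin maps send uniformisers to geometric Frobenius elements, and we use them to view characters of finite order of $F_w^*$ as characters of the absolute Galois group $G_{F_w}$. The $p$-adic cyclotomic character is denoted by $\varepsilon$, and its Hodge--Tate weight is $-1$. We write $\St\otimes\psi$ for the twist by $\psi\circ\det$ of the Steinberg representation of $\GL_n(F_w)$, and $q_w$ for the order of the residue field at $w$.

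\section{Construction of the representations}\label{Constr}

In this section, we make the following assumptions:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $F$ is a CM field which contains $\mu_{2p}$;
\item\label{A2} $w$ is a split place of $F$ above $p$.
\end{enumerate}
We let $v$ be the place of $F^+$ below $w$, and we set $d=[F^+:\Q]$. If $\zeta$ generates $\mu_{2p}$, then $F=F^+(\zeta)$ and $(\zeta-\zeta^{-1})^2$ is a unit away from $p$, so $F/F^+$ is unramified at the finite places not above $p$. Besides $d\geqslant 2$, since otherwise $F=\Q(\mu_{2p})$, in which $p$ does not split.

\begin{rk}\label{rk_enlarge}
Assumption \ref{A1} costs nothing. If $F$ is any CM field, then $F'=F(\mu_{2p})$ is a CM field such that $F'_S=F_S$, and the places of $F'$ above a split place of $F$ are split.
\end{rk}

Our goal is the following result.

\begin{thm}\label{thm_rep}
Let $n\geqslant 2$ be odd or divisible by $4$, and let $\psi$ be a character of $F_w^*$ such that $\psi^n=1$. Assume that either
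\begin{enumerate}[label=(\roman*)]
\item $F^+$ has a place above $p$ other than $v$, or
\item $v$ is the only place of $F^+$ above $p$, $\psi$ is unramified, and $n$ is a prime which is large enough in terms of $F$ and $p$.
\end{enumerate}
Then there exists a continuous representation $\rho\colon G_{F,S}\to\GL_n(\Qpb)$ whose restriction to $G_{F_w}$ has Jordan--H\"older factors $\psi,\psi\varepsilon^{-1},\dots,\psi\varepsilon^{1-n}$.
\end{thm}

\subsection{The automorphic ingredients}

Let $\U$ be the unitary group over $F^+$ of the Hermitian form $\sum_{i=1}^n x_iy_i^c$ on $F^n$. It is compact at the infinite places, and it is quasi-split at all the finite places because $n$ is odd or divisible by $4$. We identify $\U(F_v^+)$ with $\GL_n(F_w)$, and we write $\A$ for the ad\`eles of $F^+$. We will use four known results.

\begin{enumerate}[label=(R\arabic*)]

\item\label{R1} \emph{Base change} (\cite[corollaire 5.3]{Lab}, cf. also \cite[section 2]{Gue}; recall that $d\geqslant2$). Let $\pi$ be an automorphic representation of $\U(\A)$ which is trivial at infinity. There exists an isobaric sum $\Pi$ of conjugate self-dual discrete automorphic representations, on $\GL_n$ over $F$, with the following properties. Its archimedean component has the infinitesimal character of the trivial representation. It agrees with $\pi$ at the split places. It is unramified above each inert place at which $\pi$ has a nonzero vector fixed by a hyperspecial subgroup.

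\item\label{R2} \emph{Galois representations} (\cite[theorem 2.1.1]{BLGGT} and \cite[theorem 1.1]{Car}). If such a $\Pi$ is cuspidal, there is a continuous representation $\rho_\Pi\colon\Gal(\overline F/F)\to\GL_n(\Qpb)$ which is de Rham above $p$, with Hodge--Tate weights $0,1,\dots,n-1$ at every embedding, and whose Frobenius-semisimplified Weil--Deligne representation at every finite place $u$, including those above $p$, is the Langlands parameter of $\Pi_u\otimes\vert\det\vert^{(1-n)/2}$.

\item\label{R3} \emph{Euler--Poincar\'e functions} (\cite[section 3]{Serre} and \cite[theorems 2 and $2'$]{Kot}). Let $P=\PGL_n(F_w)$. Its Euler--Poincar\'e measure is the signed Haar measure $\mu$ which gives $\PGL_n(\cO_w)$ the mass $\frac1n\prod_{i=1}^{n-1}(1-q_w^i)$. There is a locally constant function $f$ with compact support on $P$ whose trace on an irreducible unitary representation is $1$ for the trivial one, $(-1)^{n-1}$ for $\St$, and $0$ otherwise. Its orbital integrals vanish at the non-elliptic elements. They are equal to $1$ at the elliptic ones if each connected centraliser is given its Euler--Poincar\'e measure, which for a compact torus is the one of total mass $1$.

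\item\label{R4} \emph{The mass formula} (\cite[proposition 2.13]{GHY}). Assume that $F/F^+$ is unramified at all the finite places, and let $\eta$ be its quadratic character. The sum of the inverses of the orders of the isometry groups of the Hermitian lattices in the genus of $\cO_F^n$, taken up to isometry, is
\[ m_n=2^{1-dn}\prod_{i=1}^n\big\vert L(1-i,\eta^i)\big\vert. \]
\end{enumerate}

For a cocompact lattice $\Delta$ in $P$, let us define
\[ e(\Delta,\psi)=m(\psi\circ\det)+(-1)^{n-1}m(\St\otimes\psi), \]
where $m(\cdot)$ denotes the multiplicity in $L^2(\Delta\backslash P)$. This makes sense since $\psi^n=1$.

\begin{lem}\label{lem_trace}
If $\Delta$ is torsion-free, then $e(\Delta,\psi)=\mu(\Delta\backslash P)$. If $n$ is prime, then for any $\Delta$,
\[ e(\Delta,\psi)=\mu(\Delta\backslash P)+\sum_{\gamma}\frac{\psi(\det\gamma)^{-1}}{\#Z_\Delta(\gamma)}, \]
where $\gamma$ ranges over the conjugacy classes of nontrivial elliptic elements of $\Delta$, and $Z_\Delta(\gamma)$ is the centraliser of $\gamma$ in $\Delta$.
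\end{lem}

\begin{proof}
Apply the Selberg trace formula for the compact quotient $\Delta\backslash P$ to the function $f\cdot(\psi\circ\det)^{-1}$. By \ref{R3}, the spectral side is $e(\Delta,\psi)$, only the elliptic classes contribute to the geometric side, and the identity contributes $\mu(\Delta\backslash P)$. An elliptic element of $\Delta$ lies in a compact torus, so it has finite order, whence the first claim. If $n$ is prime, then a lift to $\GL_n(F_w)$ of a nontrivial elliptic element $\gamma$ generates a field of degree $n$ over $F_w$. The connected centraliser $I$ of $\gamma$ is thus a compact torus, and $\gamma$ contributes $\psi(\det\gamma)^{-1}$ times
\[ \frac{\vol\big((\Delta\cap I)\backslash I\big)}{[Z_\Delta(\gamma):\Delta\cap I]}=\frac1{\#Z_\Delta(\gamma)}. \qedhere \]
\end{proof}

The next lemma is the ordinarity property of \cite{Ger}. We recall its proof, as this is where the weight matters.

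\begin{lem}\label{lem_ord}
If $\Pi$ is as in \ref{R2} and $\Pi_w\simeq\St\otimes\psi$, then the Jordan--H\"older factors of $\rho_\Pi\vert_{G_{F_w}}$ are the $\psi\varepsilon^{-j}$ for $0\leqslant j<n$.
\end{lem}

\begin{proof}
By \ref{R2}, the representation $\rho_\Pi\vert_{G_{F_w}}\otimes\psi^{-1}$ is semistable, and the linearised Frobenius of its filtered $(\varphi,N)$-module $D$ has eigenvalues $1,q_w,\dots,q_w^{n-1}$. Let $D_j$ be the sum of the eigenspaces for the first $j$ of them. It is stable under $\varphi$ and $N$, and its Newton number is $0+1+\cdots+(j-1)$. At each embedding, $D_j$ has $j$ distinct nonnegative Hodge--Tate weights, so their sum is at least this large. Weak admissibility of $D$ forces equality at every embedding. Therefore $D_j$ is weakly admissible, with weights $0,\dots,j-1$, and comes from a subrepresentation. The quotient $D_{j+1}/D_j$ has weight $j$ at every embedding and Frobenius eigenvalue $q_w^j$, so it corresponds to $\varepsilon^{-j}$.
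\end{proof}

\subsection{Existence of the automorphic representations}

We now prove theorem \ref{thm_rep}, in five steps.

\step{Step 1: Choice of the level}

For each finite place $u\nmid p$ of $F^+$, let $\cK_u\subset\U(F_u^+)$ be the stabiliser of the completion of $\cO_F^n$ at $u$. It is hyperspecial, since $u$ is unramified in $F$. For $u\mid p$, $u\neq v$, let $\cK_u$ consist of the elements of this stabiliser which are congruent to $1$ modulo $p^2$. Let $\cK=\prod_{u\neq v}\cK_u$, and let $X$ be a set of representatives for the finite set $\U(F^+)\backslash\U(\A^{\infty,v})/\cK$.

As $\U(F^+)\backslash\U(\A)$ and $\U(F^+\otimes\R)$ are compact, for each $x\in X$ the group
\[ \Gamma_x=\U(F^+)\cap x\cK x^{-1} \]
is a cocompact lattice in $\GL_n(F_w)$. The same argument applied to the centre of $\U$ shows that the scalars in $\Gamma_x$ form a cocompact lattice in $F_w^*$. The image $\Delta_x$ of $\Gamma_x$ in $P$ is therefore a cocompact lattice, and $\bigoplus_x L^2(\Delta_x\backslash P)$ is the subspace of $L^2\big(\U(F^+)\backslash\U(\A)\big)$ fixed by $\U(F^+\otimes\R)$, by $\cK$, and by the centre of $\GL_n(F_w)$. We set
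\[ e=\sum_{x\in X}e(\Delta_x,\psi). \]

\step{Step 2: It is enough to show that $e\neq0$}

If $e\neq0$, there is an automorphic representation $\pi$ of $\U(\A)$ which is trivial at infinity, has a nonzero $\cK$-fixed vector, and whose component at $v$ is either $\St\otimes\psi$ or $\psi\circ\det$.

In the first case, let $\Pi$ be given by \ref{R1}. As $\Pi_w$ is square-integrable, the isobaric sum has only one term, and this term is cuspidal since the local components of residual representations are not tempered. Moreover $\Pi$ is unramified outside $p$. By \ref{R2} and lemma \ref{lem_ord}, we may take $\rho=\rho_\Pi$.

In the second case, strong approximation for the special unitary group, which is isotropic at $v$, shows that $\pi=\theta\circ\det$ for a character $\theta$ of the adelic norm $1$ torus. Then $\chi(y)=\theta(y/y^c)$ is a Hecke character of $F$ of finite order, unramified outside $S$, and such that $\chi_w=\psi$. We may take $\rho=\bigoplus_{j=0}^{n-1}\chi\varepsilon^{-j}$.

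\step{Step 3: The case of two places above $p$}

In case (i), let $u\neq v$ be a place above $p$. Let $\gamma\in\Gamma_x$ have a scalar power. Then $\gamma$ is semisimple, and the ratios of its eigenvalues are roots of unity. They are congruent to $1$ modulo $p^2$, because $\gamma$ is conjugate to an element of $\cK_u$, so they are equal to $1$ and $\gamma$ is scalar. Thus each $\Delta_x$ is torsion-free, and $e=\sum_x\mu(\Delta_x\backslash P)$ by lemma \ref{lem_trace}. This is a sum of nonzero terms of the same sign, so case (i) is proved.

\step{Step 4: The main term in the case of one place}

We are left with case (ii), where the level cannot be shrunk and the $\Delta_x$ may have torsion. We write $\ell$ instead of $n$, and we assume that $\ell>\max(2,q_w,\vert\disc F\vert)$. The implied constants below depend only on $F$ and $p$. Note that $F/F^+$ is now unramified at all the finite places. Let
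\[ R=\cO_F[1/p],\qquad R^1=\{a\in R^*\ \vert\ aa^c=1\}. \]
The elements $x\in X$ correspond to pairwise non-isometric self-dual Hermitian $R$-lattices $L_x$ of rank $\ell$. The isometry group of $L_x$ is $\Gamma_x$, and its subgroup of scalars is $R^1$. The kernel of $\ord_w$ on $R^1$ consists of roots of unity, so $R^1$ is the product of a finite cyclic group and of $\Z$.

Let $M=\sum_x\mu(\Delta_x\backslash P)$, and let $B$ be the number of pairs formed by an $x\in X$ and a conjugacy class of elliptic elements of $\Delta_x$ whose determinant has valuation prime to $\ell$ at $w$. Since $\psi$ is unramified, the other classes give positive terms in lemma \ref{lem_trace}, so
\begin{equation}\label{eq_MB}
e\geqslant M-B.
\end{equation}

\begin{lem}\label{lem_main}
We have $M>0$ and $\log M\geqslant\frac d2\ell^2\log\ell-O(\ell^2)$.
\end{lem}

\begin{proof}
Let $\vol$ refer to the Haar measures which give mass $1$ to $\GL_\ell(\cO_w)$, to $\PGL_\ell(\cO_w)$ and to $\cO_w^*$, and let $c_0=\vol(R^1\backslash F_w^*)$, which does not depend on $\ell$. Then
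\[ m_\ell=\sum_x\vol\big(\Gamma_x\backslash\GL_\ell(F_w)\big)=c_0\sum_x\vol(\Delta_x\backslash P). \]
As $\ell$ is odd, \ref{R3} yields $M=\frac{m_\ell}{c_0\ell}\prod_{i=1}^{\ell-1}(q_w^i-1)\geqslant\frac{m_\ell}{c_0\ell}$. The factor $L(0,\eta)$ in \ref{R4} is a nonzero constant. For $i\geqslant2$, the functional equation and the bound $L(i,\eta^i)\geqslant\zeta(2)^{-d}\geqslant2^{-d}$ give
\[ \big\vert L(1-i,\eta^i)\big\vert=(\disc F^+)^{i-1/2}\left(\frac{2\,(i-1)!}{(2\pi)^i}\right)^{d}L(i,\eta^i)\geqslant\left(\frac{(i-1)!}{(2\pi)^i}\right)^{d}. \]
The result follows from Stirling's formula.
\end{proof}

\step{Step 5: The elliptic terms}

\begin{lem}\label{lem_ell}
We have $B\leqslant\exp\big(O(\ell\log\ell)\big)$.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma_x$ lift one of the elements counted by $B$, and let $a=\det\gamma\in R^1$. Then $E=F[\gamma]$ is a field of degree $\ell$ over $F$, which has only one place above $w$. As $a=N_{E/F}(\gamma)$ has valuation prime to $\ell$, this place is totally ramified.

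We claim that $\gamma^\ell=a$. Indeed, $\gamma^m\in F$ for some $m\geqslant1$, so $a^m=\gamma^{m\ell}$, and $\xi=\gamma^\ell/a$ is a root of unity. If $\xi\notin F$, then $E=F(\xi)$ is cyclic of degree $\ell$ over $F$, and totally and tamely ramified at $w$. This forces $\ell\mid q_w-1$, which we have excluded. So $\gamma^\ell\in F$, and this element is the norm of $\gamma$ since $\ell$ is odd.

After multiplying $\gamma$ by a scalar, we may assume that $a$ belongs to a fixed set of representatives for $R^1$ modulo $\ell$-th powers, of which there are at most $\ell^2$. Fix such an $a$, and let $A=R[t]/(t^\ell-a)$, with fraction field $E$. Letting $t$ act by $\gamma$ makes $L_x$ an $A$-module isomorphic to a fractional ideal of $A$, and the isomorphism class of this module together with its Hermitian form determines $x$ and the conjugacy class of $\gamma$. It is therefore enough to count the classes of fractional ideals $L$ of $A$, and for each of them the classes of self-dual Hermitian forms for which $t$ is unitary.

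\medskip

\emph{The ideals.} Let $\widetilde A$ be the integral closure of $A$ in $E$, and let $\mathfrak f$ be the conductor of $A$. The ring $A$ is \'etale over $R$ away from $\ell$. Let $\mathfrak l$ be a prime of $F$ above $\ell$, which is unramified. Over $\cO_{\mathfrak l}$, we may rescale $t$ so that $a\equiv1\bmod\ell$. If $a\not\equiv1\bmod\ell^2$, then $(y+1)^\ell-a$ is an Eisenstein polynomial, so $A$ is maximal at $\mathfrak l$. Otherwise $a$ is an $\ell$-th power, and the completion of $A$ is $\cO_{\mathfrak l}[t]/(t^\ell-1)$. This is the fibred product of $\cO_{\mathfrak l}$ and $\cO_{\mathfrak l}[\mu_\ell]$ over their common residue field, so its conductor has norm $(N\mathfrak l)^2$. It follows that $\widetilde A/\mathfrak f$ is an $\ell$-group of order at most $\ell^{4d}$, which has at most $\ell^{16d^2}$ subgroups.

After scaling $L$, the ideal $\mathfrak a=L\widetilde A$ belongs to a fixed set of at most $h_E$ representatives, where $h_E$ is the class number of $E$, and $\mathfrak{fa}\subset L\subset\mathfrak a$. As $\mathfrak a/\mathfrak{fa}\simeq\widetilde A/\mathfrak f$, there are at most $\ell^{16d^2}h_E$ classes of ideals. The number of ideals of $\cO_E$ of norm at most $Y$ is bounded by $\zeta_E(2)Y^2\leqslant2^{2d\ell}Y^2$, so Minkowski's bound gives $h_E\leqslant2^{2d\ell}\vert\disc E\vert$. Finally, $E/F$ is tame above $p$, and its discriminant divides $\ell^\ell$ away from $p$, whence
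\[ \vert\disc E\vert\leqslant\vert\disc F\vert^\ell(\ell p)^{2d\ell}. \]

\emph{The forms.} Let $h$ and $h'$ be two self-dual Hermitian forms on $L$ for which $t$ is unitary, and write $h'=h(\lambda\,\cdot,\cdot)$. The endomorphism $\lambda$ commutes with $t$, so it lies in $E$. It is fixed by the involution of $E$ which extends $c$ and inverts $t$, and $\lambda L=L$ since both forms are self-dual. The elements of $E$ with these two properties form a subgroup $W$ of $\widetilde A^*$. If $\lambda=\nu^2$ with $\nu\in W$, then multiplication by $\nu$ is an $A$-linear isometry between $h'$ and $h$. Since $\widetilde A^*$ has rank $d\ell+1$ and cyclic torsion, there are at most $[W:W^2]\leqslant2^{d\ell+2}$ classes of forms.

\medskip

Altogether, $B\leqslant\ell^{16d^2+2}\,2^{3d\ell+2}\,\vert\disc F\vert^\ell(\ell p)^{2d\ell}$.
\end{proof}

By \eqref{eq_MB} and lemmas \ref{lem_main} and \ref{lem_ell}, we have $e>0$ for all large enough $\ell$. In view of step 2, this ends the proof of theorem \ref{thm_rep}.

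\subsection{The decomposition group}

\begin{proof}[Proof of theorem \ref{thm_local}]
By remark \ref{rk_enlarge}, we may assume \ref{A1}, as this can only enlarge the maximal Abelian extension of $F_w$. Let $N$ be the kernel of $G_{F_w}\to G_{F,S}$, and let $\psi$ be a character of finite order of $G_{F_w}$. Apply case (i) of theorem \ref{thm_rep} with $n$ equal to $4$ times the order of $\psi$. As $N$ acts trivially on $\rho$, it acts trivially on its subquotient $\psi$. So $N$ fixes every finite Abelian extension of $F_w$. The fixed field of $N$ is $F_SF_w$, whence the result.
\end{proof}

\section{Determination of the image}\label{Image}

We now reduce modulo $p$ the representations of prime dimension given by theorem \ref{thm_rep}. We first list the candidates for their image, and then discard those whose Abelian sections are incompatible with ramification at $p$ only. An elimination of the same kind is carried out for explicit Galois representations in \cite[section 3.6]{Mas}.

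\subsection{Linear groups of prime degree}

\begin{lem}\label{lem_group}
Let $\ell\geqslant5$ be a prime different from $p$, and let $H$ be a finite subgroup of $\GL_\ell(\Fpb)$ which contains a scalar $z$ of order $\ell$ and has no quotient of order $\ell$. Then $H$ is irreducible, and it has a quotient which is either
\begin{enumerate}[label=(\alph*)]
\item a transitive subgroup of $\mathfrak S_\ell$,
\item an extension of a subgroup of $\SL_2(\F_\ell)$ by $\F_\ell^2$, or
\item $\SL_\ell(q)$ or $\SU_\ell(q)$, where $q$ is a power of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The determinant of a subrepresentation of dimension $m$ is a character of $H$ which maps $z$ to $z^m$. As the abelianisation of $H$ has order prime to $\ell$, we must have $\ell\mid m$, so $H$ is irreducible. If $H$ is imprimitive, it permutes $\ell$ lines transitively, and we are in case (a). We thus assume that $H$ is primitive. By Clifford's theorem, every normal subgroup is then scalar or irreducible. Let $Z$ be the centre of $H$, which is its subgroup of scalars.

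\medskip

Suppose first that $H$ has a non-scalar normal subgroup of prime power order. Being irreducible of degree $\ell$, it is a non-Abelian $\ell$-group. Its second centre $W$ is normal in $H$ and non-scalar, so it is irreducible, of nilpotency class $2$. Therefore $W/(W\cap Z)$ has order $\ell^2$, is isomorphic to $\F_\ell^2$, and carries a perfect alternating pairing given by the commutator. Conjugation preserves this pairing, whence a morphism $H\to\SL_2(\F_\ell)$. An element of its kernel acts on $W$ through multiplication by a character of $W/(W\cap Z)$, hence as an inner automorphism, so it lies in $WZ$ by Schur's lemma. Thus $H/Z$ is as in case (b).

\medskip

Otherwise, the Fitting subgroup of $H$ is $Z$. The generalised Fitting subgroup contains its centraliser, so it is not scalar, and $H$ has at least one component. The product of the components is irreducible, and acts by a tensor product with one factor of dimension at least $2$ for each of them. As $\ell$ is prime, there is a unique component $E$, and it is irreducible. Let $T$ be the simple quotient of $E$. By Schur's lemma, $O=H/EZ$ embeds in $\Out(T)$.

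If $z\in E$, then $\ell$ divides the order of the Schur multiplier of $T$. If $z\notin E$, then its image in the central extension $H/E$ of $O$ has order $\ell$, and lies in the commutator subgroup because the abelianisation of $H$ has order prime to $\ell$. Then $\ell$ divides the order of the Schur multiplier of $O$, so the Sylow $\ell$-subgroups of $\Out(T)$ are not cyclic. Since $\ell\geqslant5$, the lists of multipliers and of outer automorphism groups of the finite simple groups \cite[section 5.1]{KL} show that in both cases,
\[ T=\PSL_m(q)\ \text{ with }\ \ell\mid\gcd(m,q-1),\quad\text{or}\quad T=\PSU_m(q)\ \text{ with }\ \ell\mid\gcd(m,q+1). \]
In particular $m\geqslant\ell\geqslant5$. For such $m$, the nontrivial projective representations of $T$ have degree greater than $m$ in characteristic prime to $q$ \cite[theorem 5.3.9]{KL}. In the defining characteristic they have degree at least $m$, with equality only for the natural representation and its twists by automorphisms \cite[propositions 5.4.11 and 5.4.13]{KL}. It follows that $q$ is a power of $p$, that $m=\ell$, and that $E$ is conjugate to $\SL_\ell(q)$ or to $\SU_\ell(q)$. Its centre is then $\langle z\rangle$.

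The only outer automorphisms which preserve the class of the natural representation are the diagonal ones, and they form a group of order $\ell$. As $H$ has no quotient of order $\ell$, the group $O$ is trivial, and $Z/\langle z\rangle\simeq H/E$ has order prime to $\ell$. So $H$ is the direct product of $E$ and of a cyclic group, and we are in case (c).
\end{proof}

\subsection{Elimination of the small images}

\begin{proof}[Proof of theorem \ref{thm_quot}]
Let $G=G_{F,S}$. By Hermite's theorem, $G$ has finitely many open subgroups of any given index. By class field theory, the abelianisation of each of them is the product of a pro-$p$ group and of a finite group. Hence for each $N$ there is an integer $t_N\geqslant1$ with the following property:
\begin{equation}\label{eq_ab}
\begin{array}{c}
\text{if an open subgroup of $G$ has index at most $N$, then the prime-to-$p$ part}\\
\text{of the order of each of its finite Abelian quotients divides $t_N$.}
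\end{array}\tag{$\star$}
\end{equation}
Fix $k\geqslant1$, and let $N=\max(120,\,2t_2p^k)$. Let $\ell>\max(23,p,t_N)$ be a prime which is large enough for theorem \ref{thm_rep}, such that $p^k\nmid\ell^2-1$, and which is not of the form $(r^m-1)/(r-1)$ with $r$ a prime power and $m\geqslant2$. By \eqref{eq_ab}, no open subgroup of index at most $N$ of $G$ has a quotient of order $\ell$.

Apply theorem \ref{thm_rep} with $n=\ell$ and with $\psi$ unramified of order $\ell$. Let $\overline\rho$ be the reduction of $\rho$ on a stable lattice, and let $H\subset\GL_\ell(\Fpb)$ be its image. Since $\mu_p\subset F$, the reduction of $\varepsilon$ is trivial, so all the Jordan--H\"older factors of $\overline\rho\vert_{G_{F_w}}$ are equal to the reduction of $\psi$. A Frobenius element at $w$ therefore acts as the product of a scalar of order $\ell$ and of a unipotent matrix. Raising it to a large power of $p$, we find that $H$ contains a scalar of order $\ell$. So lemma \ref{lem_group} applies, and in its case (c) there is nothing left to prove.

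In case (a), let $Q$ be the transitive group. If $Q$ is solvable, it is an extension of a cyclic group of order dividing $\ell-1$ by a group of order $\ell$. This cyclic group has order at most $t_2p^k\leqslant N$ by \eqref{eq_ab}, so a subgroup of index at most $N$ of $G$ has a quotient of order $\ell$, a contradiction. Thus $Q$ is not solvable. By the classification of the transitive groups of prime degree \cite[sections 3.5 and 7.7]{DM}, a non-solvable one contains $\mathfrak A_\ell$ unless $\ell$ is $11$, $23$, or of the form $(r^m-1)/(r-1)$. Hence $Q=\mathfrak A_\ell$ or $\mathfrak S_\ell$.

In case (b), let $Q$ be the subgroup of $\SL_2(\F_\ell)$, and suppose that it is proper. Let $\overline Q$ be its quotient by its largest normal $\ell$-subgroup. By Dickson's classification \cite[II.8.27]{Hup}, $\overline Q$ either has order at most $120$, or has a cyclic subgroup of index at most $2$ whose order divides $\ell^2-1$. So $\#\overline Q\leqslant N$ by \eqref{eq_ab}. But the kernel of $G\to\overline Q$ surjects onto a nontrivial $\ell$-group, which is again a contradiction. Hence $Q=\SL_2(\F_\ell)$.

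It remains to estimate the density of the primes that we have left out. An odd prime $\ell\leqslant Y$ of the form $(r^m-1)/(r-1)$ has either $m=2$ and $r$ a power of $2$, or $m\geqslant3$ and $r\leqslant\sqrt Y$. There are thus $O(\sqrt Y\log Y)$ of them. The primes such that $p^k\mid\ell^2-1$ have density at most $4/\varphi(p^k)$. As $k$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Back to the base field}

\begin{proof}[Proof of theorem \ref{thm_order}]
By remark \ref{rk_enlarge}, $K_S$ contains a CM field $F$ which satisfies the hypotheses of theorem \ref{thm_quot}, and it then contains $F_S$. Choose an open normal subgroup $G'$ of $G_{K,S}$ which fixes $F$. Its image in $G_{F,S}$ has finite index, say $i$.

Let $\ell>\max(i,3)$ be one of the primes given by theorem \ref{thm_quot}, and let $Q$ be the corresponding quotient of $G_{F,S}$. The commutator subgroup of $Q$ is quasisimple, and its simple quotient $T_\ell$ is one of
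\[ \PSL_\ell(q),\quad\PSU_\ell(q),\quad\mathfrak A_\ell,\quad\PSL_2(\F_\ell). \]
As $\ell$ divides $\#T_\ell$, this commutator subgroup has no proper subgroup of index less than $\ell$, so it is contained in the image of $G'$. Since $G'$ is normal, $T_\ell$ is a composition factor of a finite quotient of $G_{K,S}$. The orders of the $T_\ell$ are unbounded, which proves (ii).

Now let $m\geqslant3$ be prime to $p$. Our set of primes has density $1$, so we may choose $\ell\equiv1\bmod m$. Then $m$ divides the orders of $\mathfrak A_\ell$ and of $\PSL_2(\F_\ell)$, since $\ell-1$ does. Moreover $\varphi(m)$ is even and less than $\ell$, so $q^{\varphi(m)}-1$ divides the orders of $\SL_\ell(q)$ and of $\SU_\ell(q)$. As $m$ divides $q^{\varphi(m)}-1$ and is prime to $\ell$, it divides $\#T_\ell$ in all cases. The powers of $p$ are provided by the cyclotomic $\Z_p$-extension of $K$, and (i) follows by taking composita.
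\end{proof}

\section{Application}\label{Appl}

\noindent\textbf{Example 1:} Imaginary quadratic fields.

\bigskip

Theorem \ref{thm_order} applies to $K=\Q(i)$ for every $p\equiv1\bmod4$, and to $K=\Q(\sqrt{-7})$ for $p=2$. Thus $\Q(\sqrt{-7})$ has extensions unramified outside $2$ whose degree is divisible by any given integer. In these examples, the totally real subfield of $K(\mu_{2p})$ has a single place above $p$, so they depend on case (ii) of theorem \ref{thm_rep}.

\bigskip

\noindent\textbf{Example 2:} The field $\Q$.

\begin{pro}
Let $p=35537$. Every positive integer divides the degree of a number field ramified only at $p$, and infinitely many non-isomorphic non-Abelian simple groups are composition factors of Galois groups of such fields. Moreover, $\Q_S\Q_p$ contains the maximal Abelian extension of $\Q_p$.
\end{pro}

\begin{proof}
The polynomial
\[ g(y)=y^4+9y^3+19y^2+10y+1 \]
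has discriminant $35537$, which is prime. It has no rational root and reduces to $(y+1)(y^3+y+1)$ modulo $2$, so it is irreducible. Its values at $0$, $-\frac12$, $-1$, $-3$, $-7$ are $1$, $-\frac5{16}$, $2$, $-20$, $176$, so its four roots are real and negative. Let $\delta$ be one of them. Then $F^+=\Q(\delta)$ is totally real of discriminant $p$, its ring of integers is $\Z[\delta]$, and $F=\Q(\sqrt\delta)$ is a CM field. The identity
\[ g(y)=(y^2+y+1)^2-y^3+8y(y+1)^2 \]
shows that the unit $\delta^3$ is a square modulo $4$. So $F/F^+$ is unramified at all the finite places, and $F\subset\Q_S$.

We have $g(18425)\equiv0\bmod p$, and $18425=5^2\cdot11\cdot67$. As $p\equiv1\bmod4$, quadratic reciprocity gives
\[ \left(\frac{11}p\right)=\left(\frac7{11}\right)=-1,\qquad\left(\frac{67}p\right)=\left(\frac{27}{67}\right)=-1. \]
Hence $\delta$ is a square modulo the prime $(p,\delta-18425)$ of $F^+$, which therefore splits in $F$. Finally, since $p$ divides $\disc F^+$ exactly once, $F^+$ has a place above $p$ of local degree $2$, and so it has at least two places above $p$. Theorems \ref{thm_order} and \ref{thm_local} thus both apply.
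\end{proof}

\begin{rk}
The same conclusions hold for every prime $p$ which is the discriminant of a totally real field $F^+$ of degree $d$ divisible by $4$, provided that $F^+$ has a totally imaginary quadratic extension $F$ unramified at the finite places. Indeed, the different $\mathfrak d$ of $F^+$ is then a prime of norm $p$ and local degree $2$, so there is another place above $p$. The root number of $L(s,\eta)=\zeta_F(s)/\zeta_{F^+}(s)$ is $1$, and it is also equal to $\eta(\mathfrak d)\,i^{\pm d}=\eta(\mathfrak d)$, so $\mathfrak d$ splits in $F$.
\end{rk}

\end{document}
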